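\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,upgreek,booktabs}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\FI}{\mathsf{FI}}
\newcommand{\RGO}{\mathrm{RGO}}
\newcommand{\law}{\operatorname{law}}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\deq}{\coloneqq}
\newcommand{\one}{\mathbf 1}
\newcommand{\bx}{\mathbf x}
\newcommand{\bX}{\mathbf X}
\newcommand{\norm}[1]{\lVert #1\rVert}
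\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\title{An accelerated gradient sliding algorithm\\ for composite log-concave sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study sampling from $\pi\propto e^{-f-g}$ on $\R^d$, where $f$ is smooth, $g$ is an arbitrary convex function available through a restricted Gaussian oracle (RGO), and $f+g$ is strongly convex with condition number $\kappa$. Liu and Chewi showed that $\tO(\kappa\sqrt d)$ gradient evaluations suffice for high accuracy. Under the same assumptions, and from a cold start, we reduce this to $\tO(\kappa^{1/2}d^{1/4}+\kappa^{2/3}d^{1/6})$. For $\kappa\le\sqrt d$, this is the square root of their bound. As in gradient sliding, the saving is paid for with the other oracle: we make $\tO(\kappa d)$ RGO calls. Both counts are polylogarithmic in the inverse accuracy. The main tools are a constant-rate velocity update that creates almost no relative entropy even far from equilibrium, and a localization cycle that turns a Wasserstein estimate into contraction of the KL divergence.
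\end{abstract}

\section{Introduction}

Consider the composite optimization problem
\[
\min_{x\in\R^d} f(x)+g(x)\,,
\]
with $f$ smooth, $g$ convex, and condition number $\kappa$. Accelerated proximal gradient methods solve it with $\cO(\sqrt\kappa\log(1/\eps))$ gradients of $f$, however irregular $g$ is~\cite{Nes13}. If $g$ is Lipschitz and only its subgradients are available, gradient sliding~\cite{Lan16} keeps this gradient count by taking many steps on $g$ between two evaluations of $\nabla f$. This is useful when $f$ involves a large data set and $g$ is a simple penalty or constraint.

In composite sampling, the target is $\pi\propto e^{-f-g}$. The proximal map of $g$ is replaced by the restricted Gaussian oracle of~\cite{LST21}, which for $h>0$ and $y\in\R^d$ returns a sample from
\[
\RGO_{g,h,y}(x)\propto\exp\Bigl(-g(x)-\frac{\norm{x-y}^2}{2h}\Bigr)\,.
\]
The corresponding question is:
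\begin{center}
\emph{How many gradients of $f$ are needed to sample from a composite log-concave distribution?}
\end{center}
The first high-accuracy samplers in this setting had linear dimension dependence~\cite{LST21,MFWB22}. Liu and Chewi~\cite{LC26} obtained $\tO(\kappa\sqrt d)$ for every convex $g$. Their method is a proximal sampler with step size about $1/(\beta\sqrt d)$, where $\beta$ is the smoothness of $f$, and it explores the target diffusively.

For $g=0$, momentum gives better rates. Exact simulation of the underdamped Langevin diffusion costs $\tO(\kappa^{2/3}d^{1/3})$ gradients~\cite{CCRZ26}. The proximal bouncy particle sampler~\cite{CCLZ26a} and reflected proximal dynamics~\cite{YGC26} cost $\tO(\kappa^{1/2}d^{1/4})$ from a warm start, and the latter work obtains $\tO(\kappa^{6/7}d^{1/4})$ from a cold start. These bounds require the whole potential to be smooth, so they do not cover constraints.

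\subsection{Contributions}

Under the assumptions of~\cite{LC26}, we sample to total variation error $\eps$ with
\[
\cO\bigl((\kappa^{1/2}d^{1/4}+\kappa^{2/3}d^{1/6})\log^4(2\kappa d/\eps)\bigr)
\]
evaluations of $f$ and $\nabla f$. Up to logarithms, this improves on $\kappa\sqrt d$ by a factor of at least $\kappa^{1/3}d^{1/4}$ for all $\kappa$ and $d$. It also improves on the two cold-start bounds just quoted for $g=0$. Our algorithm makes $\tO(\kappa d)$ RGO calls, as in~\cite{LST21}, which is a factor $\sqrt d$ more than in~\cite{LC26}. Table~\ref{tab} collects these rates.

\begin{table}[ht]
\centering\small
\caption{High-accuracy guarantees, with logarithmic factors omitted.}\label{tab}
\begin{tabular}{lllll}
\toprule
Method & $g$ & Start & Gradients of $f$ & RGO calls\\
\midrule
Chen et al.~\cite{CCRZ26} & zero & cold & $\kappa^{2/3}d^{1/3}$ & --\\
Yuan et al.~\cite{YGC26} & zero & cold & $\kappa^{6/7}d^{1/4}$ & --\\
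\cite{CCLZ26a,YGC26} & zero & warm & $\kappa^{1/2}d^{1/4}$ & --\\
Lee et al.~\cite{LST21} & convex & cold & $\kappa d$ & $\kappa d$\\
Liu and Chewi~\cite{LC26} & convex & cold & $\kappa d^{1/2}$ & $\kappa d^{1/2}$\\
\textbf{This paper} & convex & cold & $\kappa^{1/2}d^{1/4}+\kappa^{2/3}d^{1/6}$ & $\kappa d$\\
\bottomrule
\end{tabular}
\end{table}

We take the basic motion from~\cite{CCLZ26a,YGC26}. A particle makes half an oscillation around a pivot while the gradient of $f$ is frozen at an independent reference point, and then the pivot is reflected through the particle. To this we add three ingredients.
\begin{enumerate}
\item \emph{Corrected kicks.} Those works restore the missing part of the gradient by bounces, whose rate is controlled only near equilibrium. We use kicks at a constant rate, each with a small non-linear correction. The relative entropy is then almost non-increasing from any initial law.
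\item \emph{An analysis that ignores the smoothness of $g$.} The force of $g$ is supplied by an auxiliary particle that the RGO resamples rapidly. A second-order inequality for the Wasserstein distance gives an accelerated rate using only the convexity of $g$.
\item \emph{A localization cycle.} That inequality bounds only a Wasserstein distance. Applying it at geometrically increasing precisions of a Gaussian observation of the state gives a contraction in KL divergence.
\end{enumerate}
As a consequence, we also replace $\sqrt d$ by $d^{1/4}$ in the gradient bounds of~\cite{LC26} for smooth $f$ under functional inequalities.

\subsection{Other related works}

\paragraph{Composite sampling}
Fan, Yuan and Chen~\cite{FYC23} obtain $\sqrt d$ dependence for semi-smooth $g$, and Dang and Liang~\cite{DL26} use other oracles for $g$. The split distribution in \S\ref{ssec:split} and its final correction by rejection follow~\cite{LST21}. The linearized RGO that supplies our reference point is the proposal of~\cite{LC26}.

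\paragraph{Smooth sampling}
For $g=0$ and small $\kappa$, better dimension dependence is known: $d^{1/5}$~\cite{CCLZ26b}, and even $d^{o(1)}$ at constant $\kappa$ and accuracy~\cite{OAI26}. Those results require a smooth potential. The lower bounds $\widetilde\Omega(\sqrt\kappa\wedge d)$~\cite{Che+24} and $\exp(\Omega(\log^{1/3}d))$~\cite{ZS26} for $g=0$ also apply to our gradient count.

\paragraph{Kinetic samplers and localization}
Differentiating the Wasserstein distance twice is the basis of Lu's accelerated entropy decay for underdamped Langevin dynamics~\cite{Lu26}. The idea has been applied to randomized Hamiltonian Monte Carlo~\cite{MSWW26,MW26} and to the bouncy particle sampler~\cite{LL26}. We use a conditional coupling version of it. Velocity jumps that interpolate between bounces and Hamiltonian forces, at a state-dependent rate, were introduced in~\cite{MRZ20}. Our Gaussian observations are a discrete form of stochastic localization~\cite{Eld13,CE22}.

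\section{Preliminaries}

\subsection{Divergences and functional inequalities}

We write $\KL$ for relative entropy, $W_2$ for the quadratic Wasserstein distance, and $\FI(\mu\|\nu)\deq\E_\mu\norm{\nabla\log(\mu/\nu)}^2$. The standard Gaussian measure on $\R^d$ is $\gamma$, and $\uppi=3.14\ldots$. If $\nu$ is $a$-strongly log-concave, the Talagrand and log-Sobolev inequalities give~\cite{BGL14}
\begin{equation}\label{eq:lsi}
\frac a2\,W_2^2(\mu,\nu)\le\KL(\mu\|\nu)\le\frac1{2a}\,\FI(\mu\|\nu)\,.
\end{equation}
Moreover, for $X\sim\nu$, every $\ell$-Lipschitz function of $X$ is sub-Gaussian about its mean with variance proxy $\ell^2/a$. Integrating this bound for linear functions against a Gaussian gives
\begin{equation}\label{eq:square}
\E\exp\bigl(a\,\norm{X-\E X}^2/4\bigr)\le2^{d/2}\,.
\end{equation}
We also use the Donsker--Varadhan formula $\KL(\mu\|\nu)=\sup_\phi\{\E_\mu\phi-\log\E_\nu e^\phi\}$.

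\subsection{Restricted Gaussian oracle and the split distribution}\label{ssec:split}

For $h>0$, define $g_h$ by
\[
e^{-g_h(x)}\deq\int\exp\Bigl(-g(z)-\frac{\norm{x-z}^2}{2h}\Bigr)\,\dd z\,.
\]
By Pr\'ekopa's theorem, $g_h$ is convex. It is $1/h$-smooth, and $\nabla g_h(x)=(x-m(x))/h$, where $m(x)$ is the mean of $\RGO_{g,h,x}$. For $b\in\R^d$ and $t\ge0$ (with $t>0$ in the case of $\mu_{t,b}$), let
\[
\mu_{t,b}(x)\propto\exp\Bigl(-g_h(x)-\frac t2\,\norm x^2+\ip bx\Bigr)\,,\qquad
\nu_{t,b}(x)\propto\exp\Bigl(-f(x)-g_h(x)-\frac t2\,\norm x^2+\ip bx\Bigr)\,.
\]
One RGO call gives an exact sample from $\mu_{t,b}$:
\begin{equation}\label{eq:draw}
z\sim\RGO_{g,\,h+1/t,\,b/t}\,,\qquad x\sim\cN\Bigl(\frac{b+z/h}{t+1/h},\,\frac{I_d}{t+1/h}\Bigr)\,.
\end{equation}
We call $\tilde\pi\deq\nu_{0,0}$ the \emph{split distribution}.

\section{Main results}

\begin{theorem}\label{thm:main}
Let $\pi\propto e^{-f-g}$ be a probability density on $\R^d$. Assume that $f$ is $\alpha_f$-convex and $\beta$-smooth, and that $g$ is proper, closed and $\alpha_g$-convex, with $0\le\alpha_g\le\beta$ and $\alpha\deq\alpha_f+\alpha_g>0$. Let $\kappa\deq1\vee\beta/\alpha$ and $\eps\in(0,1)$. Given $x_*=\arg\min(f+g)$, a first-order oracle for $f$, and the RGO for $g$, Algorithm~\ref{alg:main} returns a sample whose law is within $\eps$ of $\pi$ in total variation. It uses
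\[
\cO\Bigl(\bigl(\kappa^{1/2}d^{1/4}+\kappa^{2/3}d^{1/6}\bigr)\log^4\frac{2\kappa d}\eps\Bigr)
\]
evaluations of $f$ and $\nabla f$, and $\cO(\kappa d\log^4(2\kappa d/\eps))$ calls to the RGO.
\end{theorem}

\begin{remark}\label{rem}\leavevmode
\begin{itemize}
\item The bounds hold on every execution, once we stop the algorithm when it exceeds its budget. Apart from oracle calls, it draws elementary random variables, solves a harmonic oscillator, and evaluates and inverts the univariate Gaussian distribution function. We treat these operations as exact.
\item By the reduction in \S\ref{ssec:reduction}, we assume from now on that $f$ is $\alpha$-convex and $\beta$-smooth, $g$ is convex, both are minimized at $x_*=0$, and $\kappa=\beta/\alpha$.
\item The trade against~\cite{LC26} is favorable when a gradient costs more than about $\sqrt d$ RGO calls. An example is logistic regression with many more than $\sqrt d$ observations and an $\ell_1$ penalty or a box constraint.
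\end{itemize}
\end{remark}

\paragraph{Parameters}
Fix a small universal constant $c_0>0$ and a large one $C_0$. Set
\begin{gather*}
L\deq C_0\log\frac{2\kappa d}\eps\,,\qquad\bar d\deq d+L\,,\qquad h\deq\frac{c_0}{\beta\bar d}\,,\qquad
n\deq L\,\bigl(\kappa^{1/2}\bar d^{1/4}\vee\kappa^{2/3}\bar d^{1/6}\bigr)\,,\\
t_j\deq(2^j-1)\,\alpha\,,\qquad J\deq\lceil\log_2(1+4\kappa e^{L/2})\rceil\le L\,.
\end{gather*}
The distribution $\nu_{t,b}$ is $\alpha_t$-strongly log-concave, where $\alpha_t\deq\alpha+t$. When it is the target, we use
\begin{gather*}
\eta\deq\frac1{\alpha n^2}\wedge\frac1{\alpha_t}\,,\qquad T\deq\uppi\sqrt\eta\,,\qquad N\deq\Bigl\lceil\frac{2\uppi}{\sqrt{\alpha_t\eta}}\Bigr\rceil\,,\qquad\chi\deq\beta\sqrt{\eta/\alpha_t}\,,\\
r_0\deq\beta\sqrt{72\eta\bar d}\,,\qquad k_0\deq\frac{c_0}{L^2\,(1+\chi)}\,,\qquad\lambda\deq\frac{r_0}{k_0}\,,\qquad\omega\deq\frac L{c_0h\sqrt{\alpha_t}}\,.
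\end{gather*}
These choices satisfy
\begin{equation}\label{eq:params}
\beta\eta\sqrt{\bar d}\le1\,,\qquad\alpha_t\eta\le1\,,\qquad NT\le23/\sqrt{\alpha_t}\,.
\end{equation}

Algorithm~\ref{alg:run} is the core of the method. Its state consists of a position $x$, a velocity $v$, an auxiliary particle $z$, a pivot $y$, and a reference point $\tilde x$. The reference point is drawn from
\[
\mu^y\deq\mu_{t+1/\eta,\;b+y/\eta-\nabla f(y)}\,.
\]
The kick map $S_\delta$ is defined in \S\ref{sec:kickproof}. The output time $\varsigma$ is drawn as follows. Choose $k\in\{1,\dots,N-1\}$ with probability $p_k\propto\sin(\uppi k/N)$, and $s\in[0,T]$ with density $\sin(s/\sqrt\eta)/(2\sqrt\eta)$. Then let $\varsigma$ be one of $(k-1)T+s$, $kT$, and $kT+s$, with equal probabilities.

\begin{algorithm}[ht]
\caption{\textsc{SlidingSampler}}\label{alg:main}
\begin{algorithmic}
\For{$\lceil15L\rceil$ independent trials}
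\State Draw $x\sim\mu_{2\beta,0}$, and apply $x\gets\textsc{Cycle}(x)$ a total of $\lceil40L\rceil$ times.
\State Draw $z\sim\RGO_{g,h,x}$. Set $\Theta\gets f(x)-f(z)-\ip{\nabla f(z)}{x-z}-\frac h2\norm{\nabla f(z)}^2$.
\State With probability $e^{\Theta-1}\one\{|\Theta|\le1\}$, stop and \textbf{return} $z$.
\EndFor
\State \textbf{Return} $x_*$.
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{\textsc{Cycle}$(x)$}\label{alg:cycle}
\begin{algorithmic}
\State $b_0\gets0$.
\For{$j=0$ to $J-1$}
\State $x\gets\textsc{Run}(x,t_j,b_j)$.
\State Draw $b_{j+1}\sim\cN(b_j+2^j\alpha x,\;2^j\alpha I_d)$.
\EndFor
\State \textbf{Return} a draw from $\mu_{t_J,\,b_J-\nabla f(x)}$.
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{\textsc{Run}$(x,t,b)$}\label{alg:run}
\begin{algorithmic}
\State Draw $y\sim\cN(x,\eta I_d)$ and, independently, the output time $\varsigma$.
\For{$k=0$ to $N-1$}
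\State If $k\ge1$, reflect the pivot: $y\gets2x-y$.
\State Draw $v\sim\gamma$, $z\sim\RGO_{g,h,x}$, and $\tilde x\sim\mu^y$ independently.
\State During the time interval $[kT,(k+1)T]$, follow
\Statex\qquad\qquad\qquad$\dot x=v\,,\qquad\dot v=-\nabla f(\tilde x)-tx+b-(x-z)/h-(x-y)/\eta\,,$
\State interrupted by two independent Poisson clocks:
\State\quad at rate $\omega$, redraw $z\sim\RGO_{g,h,x}$;
\State\quad at rate $\lambda$, set $v\gets S_\delta(v)$ with $\delta=(\nabla f(x)-\nabla f(\tilde x))/\lambda$.
\EndFor
\State \textbf{Return} the position at time $\varsigma$.
\end{algorithmic}
\end{algorithm}

\paragraph{Extensions to other settings}
The theorem also improves the smooth cases of~\cite[Theorem~3.3]{LC26}.

\begin{theorem}\label{thm:ext}
Let $\pi\propto e^{-f-g}$, with $f$ $\beta$-smooth and $g$ proper, closed and convex. Assume access to a first-order oracle for $f$, the RGO for $g$, the proximal map of $f+g$, and a sample from $\rho_0$. Then total variation error $\eps$ is achieved with $\tO(Kd^{1/4})$ evaluations of $f$ and $\nabla f$, $\tO(Kd)$ RGO calls, and $\cO(K)$ proximal calls. Here $\kappa\deq1\vee\beta/\alpha$, and $K$ is given by
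\[
\begin{array}{ccc}
\text{log-Sobolev constant }1/\alpha&\text{Poincar\'e constant }1/\alpha&\pi\text{ log-concave}\\[0.4em]
\kappa\log\frac{2+\KL(\rho_0\|\pi)}\eps&\kappa\log\frac{2+\chi^2(\rho_0\|\pi)}\eps&1+\beta\,W_2^2(\rho_0,\pi)/\eps^2
\end{array}
\]
\end{theorem}

Both theorems are proved in \S\ref{ssec:final}.

\section{Analysis of the corrected kick}

The flow in Algorithm~\ref{alg:run} omits the force $-r$, where $r\deq\nabla f(x)-\nabla f(\tilde x)$. The plain kick $v\mapsto v-r/\lambda$ at rate $\lambda$ restores it on average. However, each such kick can add $\norm{r/\lambda}^2/2$ to the relative entropy, which is too much for high accuracy. The next result shows that a small change in the length of the kick makes this cost exponentially small.

\begin{theorem}\label{thm:kick}
There are universal constants $c,C>0$ such that the following holds for $L\ge1$ and $k_0\le c/\sqrt L$. For each $\delta\in\R^d$ there are a map $S_\delta(v)=v-(1+\xi_\delta(v))\,\delta$, a function $\psi_\delta$ with $|\psi_\delta(v)|\le\norm\delta\norm v+\norm\delta^2$, and a number $\tau_\delta\ge0$, all measurable in $\delta$, such that
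\begin{equation}\label{eq:kick}
(S_\delta)_\#(e^{\psi_\delta}\gamma)=\bigl(1+\tau_\delta+\psi_\delta-\ip\delta\cdot\bigr)\,\gamma\,.
\end{equation}
If $\norm\delta>k_0$, then $\xi_\delta=0$ and $\tau_\delta=\norm\delta^2/2$. If $\norm\delta\le k_0$, then
\[
\tau_\delta\le Ck_0^2e^{-L}\,,\qquad|\xi_\delta|\le\xi_0\deq Ck_0L\,,\qquad|\E_\gamma\xi_\delta|\le C\xi_0e^{-L}\,.
\]
\end{theorem}

The proof is in \S\ref{sec:kickproof}. In~\eqref{eq:kick}, the term $\ip\delta\cdot$ cancels the imbalance caused by the omitted force. The weight $\psi_\delta$ drops out of the entropy balance, and $\tau_\delta$ bounds the entropy created per kick (Lemma~\ref{lem:entropy}).

\section{Proof of the main theorem}

\subsection{Preliminaries}

We use two more known results.

\begin{lemma}[{\cite[\S5.4]{LC26}}]\label{lem:gap}
If $e^{-F}$ is proportional to a log-concave probability density on $\R^p$, then $\E\exp((F-\inf F)/2)\le2^p$ under that density.
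\end{lemma}

\begin{lemma}[{Caffarelli~\cite{Caf00}; see also~\cite{CP23}}]\label{lem:caff}
Let $e^{-P}$ be a smooth probability density with finite second moment and $\nabla^2P\preceq a_1I_d$. The optimal transport map from it to any $a_2$-strongly log-concave measure is $\sqrt{a_1/a_2}$-Lipschitz.
\end{lemma}

The notation $\lesssim$ hides universal constants, which do not depend on $c_0$ except when we count oracle calls. Put
\[
\theta\deq\frac1{100L}\,,\qquad\zeta\deq\bar d\,e^{-L}\,.
\]

Until the end of \S\ref{ssec:run}, we fix $t$ and $b$, and write $\nu\deq\nu_{t,b}\propto e^{-U}$. The reference law for the state $\bx=(x,v,z,y,\tilde x)$ is
\[
\Pi(\bx)\deq\nu(x)\;\gamma(v)\;\RGO_{g,h,x}(z)\;\cN(y;x,\eta I_d)\;\mu^y(\tilde x)\,.
\]
Under $\Pi$, the conditional law of $x$ given $y$ is $\nu^y\deq\nu_{t+1/\eta,\,b+y/\eta}$.

We start \textsc{Run} from a law $q$ with $H\deq\KL(q\|\nu)<\infty$. Let $\bX_s=(X_s,V_s,Z_s,Y_s,\tilde X_s)$ be the state at time $s$, let $\rho_s$ be its law, and let $q_s\deq\law(X_s)$. We call $[kT,(k+1)T]$ the $k$-th \emph{arc}. The flow and all jumps have linear growth, the jump rates are constant, and $q$ has a finite second moment by~\eqref{eq:lsi}. Hence $\E\norm{\bX_s}^2$ is bounded on $[0,NT]$.

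\subsection{Concentration of the residual force}

\begin{lemma}\label{lem:residual}
There is a universal constant $C_1$ such that, for every law $\rho$ of the state and every measurable field of unit vectors $e=e(y)$,
\begin{align}
\E_\rho\bigl[\norm r^2\,\one\{\norm r>r_0\}\bigr]&\lesssim\beta^2\eta\,\bigl(\KL(\rho\|\Pi)+e^{-L}\bigr)\,,\label{eq:res1}\\
\E_\rho\bigl[\ip re^2\,\one\{\ip re^2>2C_1L\beta^2\eta\}\bigr]&\lesssim\beta^2\eta\,\bigl(\KL(\rho\|\Pi)+e^{-L}\bigr)\,.\label{eq:res2}
\end{align}
\end{lemma}

\begin{proof}
Under $\Pi$ and given $y$, the points $x\sim\nu^y$ and $\tilde x\sim\mu^y$ are independent and $1/\eta$-strongly log-concave. Let $\sigma_y^2\deq\E_{\nu^y}\norm{x-y}^2$. Since $\nabla\log(\nu^y/\mu^y)=\nabla f(y)-\nabla f$, inequality~\eqref{eq:lsi} gives
\[
W_2(\nu^y,\mu^y)\le\beta\eta\,\sigma_y\,.
\]
As $x-y\sim\cN(0,\eta I_d)$, Jensen's inequality gives $\E_\Pi\exp(\sigma_y^2/(4\eta))\le2^{d/2}$.

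We have $\norm r/\beta\le\norm{x-\E[x\mid y]}+\norm{\tilde x-\E[\tilde x\mid y]}+\sigma_y$. By~\eqref{eq:square} and H\"older's inequality,
\[
\E_\Pi\exp\bigl(\norm r^2/(36\beta^2\eta)\bigr)\le2^{d/2}\,.
\]
Next, given $y$, the variable $\ip re$ is sub-Gaussian about its mean with variance proxy $2\beta^2\eta$. By~\eqref{eq:params}, its squared mean is at most $\beta^4\eta^2\sigma_y^2\le\beta^2\eta\cdot\sigma_y^2/(\eta d)$. Jensen's inequality gives $\E_\Pi\exp(\sigma_y^2/(4\eta d))\le\sqrt2$. So for a large enough $C_1$,
\[
\E_\Pi\exp\bigl(\ip re^2/(C_1\beta^2\eta)\bigr)\le2\,.
\]

Finally, suppose that $R\ge0$ and $\E_\Pi e^R\le M$. Then $\E_\Pi\exp(\frac12R\,\one\{R>2a\})\le1+Me^{-a}$, and the Donsker--Varadhan formula gives
\[
\E_\rho[R\,\one\{R>2a\}]\le2\,\KL(\rho\|\Pi)+2Me^{-a}\,.
\]
Apply this to the two exponential moments above, with $a=\bar d$ and $a=L$, respectively.
\end{proof}

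\subsection{Entropy along the dynamics}

The particle $Z_s$ exerts the force $-\nabla g_h(X_s)$ up to an error $(Z_s-m(X_s))/h$. We track the conditional mean
\[
B_s\deq\E[Z_s-m(X_s)\mid X_s,Y_s]\,.
\]

\begin{lemma}\label{lem:entropy}
Let $\bar H\deq(1+\theta)\,(H+\zeta)$. For all $s\in[0,NT]$,
\[
\KL(\rho_s\|\Pi)+\zeta+\frac\omega{2h}\int_0^s\E\norm{B_{s'}}^2\,\dd s'\le\bar H\,.
\]
\end{lemma}

\begin{proof}
Consider one arc, with time shifted to start at $0$. Write $\psi=\psi_\delta(v)$ and $\tau=\tau_\delta$, where $\delta=r/\lambda$. View $B_s$ as a fixed function of $(x,y)$, and set
\[
\vartheta_s(\bx)\deq\frac1h\ip{B_s}{z-m(x)}-\frac1{2h}\norm{B_s}^2\,.
\]
Since $\RGO_{g,h,x}$ is $1/h$-strongly log-concave, the integral of $e^{\vartheta_s}$ over $z\sim\RGO_{g,h,x}$ is at most $1$. Define a weight on paths by
\[
\log M_s\deq\sum_{\text{kicks}}\psi+\sum_{\text{redraws of }z}\vartheta-\lambda\int_0^s(\psi+\tau)\,\dd s'\,.
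\]
The sums run over the jumps up to time $s$, and their terms are evaluated just before each jump. We claim that, for the process started from $\Pi$,
\begin{equation}\label{eq:FK}
\E_\Pi[M_s\,\phi(\bX_s)]\le\Pi(\phi)\qquad\text{for all measurable }\phi\ge0\,.
\end{equation}

To prove this, let $\Lambda\deq\omega+\lambda\,(1+\tau+\psi-\ip\delta v)$, which is non-negative by~\eqref{eq:kick}. The two kinds of jumps, with their rates and weights, together send $\Pi$ to a measure at most $\Lambda\Pi$. For kicks this is~\eqref{eq:kick}, and for redraws it is the bound on $e^{\vartheta_s}$.

Between jumps, the flow preserves volume, and $-\log\Pi$ changes at rate $\ip rv=\lambda\ip\delta v$. Survival contributes the rate $-(\lambda+\omega)$, and the weight contributes $-\lambda\,(\psi+\tau)$. Hence, along a flow line, a weighted density with respect to $\Pi$ is multiplied by $\exp(-\int\Lambda)$.

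Now induct on $i$, keeping only paths with fewer than $i$ jumps. Suppose their weighted density is at most $1$ at all times. Decomposing at the last jump, the weighted density of paths with fewer than $i+1$ jumps is at most
\[
e^{-\int_0^s\Lambda}+\int_0^s\Lambda(\bx_{s'})\,e^{-\int_{s'}^s\Lambda}\,\dd s'=1\,.
\]
Here the integrals follow the flow line $(\bx_{s'})$ that ends at the given point. Letting $i\to\infty$ proves~\eqref{eq:FK}.

The path laws started from $\rho_0$ and from $\Pi$ have relative entropy $\KL(\rho_0\|\Pi)$. The Donsker--Varadhan formula and~\eqref{eq:FK} therefore give, for bounded $\phi$,
\[
\E[\phi(\bX_s)+\log M_s]\le\KL(\rho_0\|\Pi)+\log\Pi(e^\phi)\,.
\]
Optimize over $\phi$. In $\E\log M_s$, the terms involving $\psi$ cancel by the compensation formula for Poisson sums, and $\E\vartheta_s=\E\norm{B_s}^2/(2h)$. We obtain
\begin{equation}\label{eq:balance}
\KL(\rho_s\|\Pi)+\frac\omega{2h}\int_0^s\E\norm{B_{s'}}^2\,\dd s'\le\KL(\rho_0\|\Pi)+\lambda\int_0^s\E\tau\,\dd s'\,.
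\end{equation}
In particular, the relative entropy stays bounded. Theorem~\ref{thm:kick} and~\eqref{eq:res1} give
\[
\lambda\,\E\tau\lesssim\frac{\beta^2\eta}\lambda\,\bigl(\KL(\rho_s\|\Pi)+\zeta\bigr)\,.
\]

The operations between arcs preserve $\Pi$, so they do not increase the relative entropy. At the start of the run it equals $H$. Finally,
\[
NT\beta^2\eta/\lambda\lesssim\chi k_0\le c_0/L^2\,,
\]
and Gr\"onwall's inequality completes the proof.
\end{proof}

\subsection{A second-order Wasserstein inequality}

Define
\[
u(s)\deq W_2^2(q_s,\nu)\,,\qquad\Gamma(s)\deq\bar H-\KL(q_s\|\nu)\,,\qquad
\mathcal S(s)\deq4\Gamma(s)+\theta\bar H+\frac{4\,\E\norm{B_s}^2}{\alpha_th^2}\,.
\]
By the chain rule and Lemma~\ref{lem:entropy}, $\Gamma(s)$ bounds the conditional relative entropy of all the other variables given $X_s$. Let $u_k\deq u(kT)$, and let $u_k^Y$ be the squared $W_2$ distance between the law of the $k$-th pivot and $\nu*\cN(0,\eta I_d)$. Averages over the $k$-th arc are denoted by
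\[
\langle\phi\rangle_k\deq\int_0^T\phi(kT+s)\,\frac{\sin(s/\sqrt\eta)}{2\sqrt\eta}\,\dd s\,.
\]

\begin{lemma}[One arc]\label{lem:arc}
For $0\le k\le N-1$,
\[
u_k+u_{k+1}+2\alpha_t\eta\,\langle u\rangle_k\le\Bigl(2-\frac{\alpha_t\eta}4\Bigr)\,u_k^Y+2\eta\,\langle\mathcal S\rangle_k\,.
\]
\end{lemma}

\begin{proof}
Shift time so that the arc is $[0,T]$, and write $Y$ for its pivot and $u^Y\deq u_k^Y$.

\emph{The coupling.} The law of $Y$ has a density. Let $Y'$ be the image of $Y$ under the optimal map to $\nu*\cN(0,\eta I_d)$, and put $D_Y\deq Y-Y'$. For regularity, fix $\sigma\in(0,1)$ and an independent $G\sim\gamma$, and set
\[
X_s^\sigma\deq X_s+\sigma G\,,\qquad\bar u(s)\deq\E\,W_2^2\bigl(\law(X_s^\sigma\mid Y),\,\nu^{Y'}\bigr)\,.
\]
The function $\bar u$ is Lipschitz, because $s\mapsto X_s$ is Lipschitz in $L^2$.

Fix $s\in(0,T)$. Let $X'$ be the image of $X_s^\sigma$ under the conditional optimal map, and put
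\[
D\deq X_s^\sigma-X'\,,\qquad\Delta\deq D-D_Y\,.
\]
Then $X'\sim\nu$, so $\bar u(s)=\E\norm D^2\ge W_2^2(\law X_s^\sigma,\nu)$. The negative log-density of $X_s^\sigma$ given $Y$ has Hessian at most $\sigma^{-2}I_d$. By Lemma~\ref{lem:caff}, $D=\mathcal D(X_s^\sigma,Y)$, where $\mathcal D$ is $(1+\sqrt\eta/\sigma)$-Lipschitz in its first argument.

Conditionally on $(X_s,Y,G)$, couple $V_s$ optimally with $V'\sim\gamma$. By~\eqref{eq:lsi}, $\E\norm{V_s-V'}^2\le2\Gamma(s)$. Let $(X'_a)_{a\in\R}$ be the Hamiltonian trajectory from $(X',V')$ for the potential $U+\norm{\cdot-Y'}^2/(2\eta)$. Given $Y$, each $X'_a$ has law $\nu^{Y'}$. The initial force on this trajectory is
\[
F'\deq-\nabla U(X')-(X'-Y')/\eta\,.
\]

\emph{The second derivative.} The actual velocity satisfies $\dd V_s=F_s\,\dd s+\dd\mathcal M_s$. Here $\mathcal M$ is the compensated sum of the kicks, a martingale whose expected quadratic variation grows at a bounded rate, and
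\[
F_s=-\nabla U(X_s)-\frac{X_s-Y}\eta+\frac{Z_s-m(X_s)}h-\xi_\delta(V_s)\,r\,.
\]
For small $a>0$, the couplings $(X^\sigma_{s\pm a},X'_{\pm a})$ give
\begin{align*}
\bar u(s+a)-2\bar u(s)+\bar u(s-a)
&\le2\,\E\ip D{(X_{s+a}-2X_s+X_{s-a})-(X'_a-2X'+X'_{-a})}\\
&\qquad+\sum_\pm\E\norm{(X_{s\pm a}-X_s)-(X'_{\pm a}-X')}^2\,.
\end{align*}
In the following expansions, the constants in $O(\cdot)$ may depend on all the parameters, but not on $s$. The last sum equals $2a^2\,\E\norm{V_s-V'}^2+O(a^{5/2})$. Since $\nabla U$ is Lipschitz, $X'_a-2X'+X'_{-a}=a^2F'+O(a^3)$ in $L^2$. Also,
\[
X_{s+a}-2X_s+X_{s-a}=\int_{s-a}^{s+a}(a-|s'-s|)\,(F_{s'}\,\dd s'+\dd\mathcal M_{s'})\,.
\]
The martingale part has $L^2$ norm $O(a^{3/2})$. It is orthogonal to $\mathcal D(X^\sigma_{s-a},Y)$, which differs from $D$ by $O(a)$ in $L^2$. It therefore contributes $O(a^{5/2})$. The drift part divided by $a^2$ converges to $F_s$ in $L^2(\dd s\otimes\mathbb P)$, locally in $(0,T)$.

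Thus, in the sense of distributions,
\[
\bar u''\le4\Gamma+2\,\E\ip D{F_s-F'}\,.
\]
Replace $X_s$ by $X_s^\sigma$ in the first two terms of $F_s$, at a cost $O(\sigma)$. Then use the strong convexity of $U$ and the identity $2\ip D\Delta=\norm D^2-\norm{D_Y}^2+\norm\Delta^2$. With $\bar\xi\deq\E[\xi_\delta(V_s)\mid X_s,Y,\tilde X_s]$, we get
\begin{equation}\label{eq:virial}
\bar u''+\frac{\bar u-u^Y}\eta\le4\Gamma-2\alpha_t\bar u-\frac{\E\norm\Delta^2}\eta+\frac2h\,\E\ip D{B_s}-2\,\E[\bar\xi\,\ip rD]+O(\sigma)\,.
\end{equation}

\emph{The error terms.} By Young's inequality,
\[
\frac2h\,\E\ip D{B_s}\le\frac{\alpha_t}4\,\bar u+\frac{4\,\E\norm{B_s}^2}{\alpha_th^2}\,.
\]
Write $D_Y=\norm{D_Y}\,e$, where $e$ is a unit vector depending only on $Y$. Since $\bar\xi=0$ when $\norm r>r_0$,
\[
2\,|\E[\bar\xi\,\ip rD]|\le\frac{\E\norm\Delta^2}{2\eta}+\frac{\alpha_t}8\,u^Y+\mathcal E\,,\qquad
\mathcal E\deq2\eta r_0^2\,\E\bar\xi^2+\frac8{\alpha_t}\,\E[\bar\xi^2\ip re^2]\,.
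\]
Under $\Pi$, the velocity is standard Gaussian given $(x,y,\tilde x)$. Theorem~\ref{thm:kick}, Pinsker's inequality and Lemma~\ref{lem:entropy} therefore give $\E\bar\xi^2\lesssim\xi_0^2\bar H$. Splitting at the threshold in~\eqref{eq:res2}, and using $|\bar\xi|\le\xi_0$ above it, we get
\[
\E[\bar\xi^2\ip re^2]\lesssim L\beta^2\eta\,\xi_0^2\bar H\,.
\]
By~\eqref{eq:params}, $\eta r_0^2\le72$. Hence
\begin{equation}\label{eq:friction}
\mathcal E\lesssim\xi_0^2\,(1+L\chi^2)\,\bar H\lesssim c_0^2\bar H/L\,,
\end{equation}
and $\mathcal E\le\theta\bar H$ when $c_0$ is small. Finally, $\alpha_t\eta\le1$ implies
\[
\frac{\alpha_t}4\,u^Y\le\frac{\alpha_t}2\,\bar u+\frac{\E\norm\Delta^2}{2\eta}\,.
\]
Inserting these bounds in~\eqref{eq:virial} yields
\[
\bar u''+\frac{\bar u-u^Y}\eta\le-\alpha_t\bar u-\frac{\alpha_t}8\,u^Y+\mathcal S+O(\sigma)\,.
\]

\emph{Integration over the half period.} The last inequality shows that $\bar u$ is the sum of a concave function and a $C^1$ function. We may thus integrate by parts twice against $\sin(s/\sqrt\eta)/(2\sqrt\eta)$. The left side becomes
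\[
\frac{\bar u(0)+\bar u(T)-2u^Y}{2\eta}\,.
\]
Use $\bar u(s)\ge W_2^2(\law X_s^\sigma,\nu)$ and let $\sigma\to0$.
\end{proof}

\begin{lemma}[One reflection]\label{lem:reflect}
For $1\le k\le N-1$, we have $u_{k-1}^Y+u_k^Y\le2u_k+4\eta\,\Gamma(kT)$.
\end{lemma}

\begin{proof}
The two pivots are $X\pm\sqrt\eta\,P$, where $X=X_{kT}$ and $P$ is a random vector. Let $X'\sim\nu$ be the optimal image of $X$. Conditionally on $X$, couple $P$ optimally with $P'\sim\gamma$. By~\eqref{eq:lsi}, $\E\norm{P-P'}^2\le2\Gamma(kT)$. Both $X'\pm\sqrt\eta\,P'$ have law $\nu*\cN(0,\eta I_d)$, so the parallelogram law gives the claim.
\end{proof}

\subsection{Analysis of one run}\label{ssec:run}

\begin{lemma}\label{lem:run}
If the input of \textsc{Run} has law $q$, then its output law $q'$ satisfies
\[
\KL(q'\|\nu)+\frac{\alpha_t}{32}\,W_2^2(q',\nu)\le(1+2\theta)\,\bigl(\KL(q\|\nu)+\zeta\bigr)\,.
\]
\end{lemma}

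\begin{proof}
Add Lemma~\ref{lem:arc} for the arcs $k-1$ and $k$, and apply Lemma~\ref{lem:reflect}. This gives
\[
\frac{u_{k-1}-2u_k+u_{k+1}}\eta+\frac{\alpha_t}2\,u_k+2\alpha_t\,\bigl(\langle u\rangle_{k-1}+\langle u\rangle_k\bigr)
\le8\,\Gamma(kT)+2\,\bigl(\langle\mathcal S\rangle_{k-1}+\langle\mathcal S\rangle_k\bigr)\,.
\]
Multiply by $p_k$ and sum over $1\le k\le N-1$. Summation by parts and $u_0,u_N\ge0$ give
\[
\sum_kp_k\,(u_{k-1}-2u_k+u_{k+1})\ge-\frac{\uppi^2}{N^2}\sum_kp_ku_k\ge-\frac{\alpha_t\eta}4\sum_kp_ku_k\,.
\]
Since $p_k\lesssim1/N$, Lemma~\ref{lem:entropy} bounds the total contribution of the terms involving $B_s$ by a universal constant times
\[
\frac1{\alpha_th^2N\sqrt\eta}\int_0^{NT}\E\norm{B_s}^2\,\dd s\lesssim\frac{\bar H}{\sqrt{\alpha_t}\,h\omega}=\frac{c_0\bar H}L\,.
\]
For small $c_0$, that contribution is at most $\theta\bar H$. By the definition of $\varsigma$, we conclude that
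\[
\frac{3\alpha_t}4\,\E u(\varsigma)\le24\,\E\Gamma(\varsigma)+5\theta\bar H\,.
\]
Equivalently,
\[
\E\,\KL(q_\varsigma\|\nu)+\frac{\alpha_t}{32}\,\E u(\varsigma)\le\Bigl(1+\frac{5\theta}{24}\Bigr)\bar H\,.
\]
Both $\KL(\cdot\|\nu)$ and $W_2^2(\cdot,\nu)$ are convex under mixtures, and $q'=\E q_\varsigma$.
\end{proof}

\subsection{Contraction along the localization cycle}

\begin{lemma}\label{lem:cycle}
If the input of \textsc{Cycle} has law $q$, then its output law $q'$ satisfies
\[
\KL(q'\|\tilde\pi)\le0.97\,\KL(q\|\tilde\pi)+(J+1)\,\zeta\,.
\]
\end{lemma}

\begin{proof}
We compare with a reference experiment. In it, one point $x\sim\tilde\pi$ is held fixed, and $b_1,\dots,b_J$ are generated from it by the same Gaussian rule. Since $t_{j+1}-t_j=2^j\alpha=\alpha_{t_j}$, Bayes' formula shows that the law of $x$ given $b_1,\dots,b_j$ is then $\nu_{t_j,b_j}$.

Let $O_j$ be the relative entropy of the actual $(b_1,\dots,b_j)$ with respect to the reference. Condition on these vectors. Let $H_j$ and $H_j'$ be the expected relative entropies of $x$ with respect to $\nu_{t_j,b_j}$ before and after the $j$-th run. Let $\mathcal W_j$ be the expected squared $W_2$ distance after that run.

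Both experiments generate $b_{j+1}$ from $x$ by the same kernel, so the chain rule gives
\[
O_{j+1}+H_{j+1}=O_j+H_j'\,.
\]
By an optimal coupling and the joint convexity of $\KL$,
\[
O_{j+1}-O_j\le\frac{\alpha_{t_j}}2\,\mathcal W_j\,.
\]
Lemma~\ref{lem:run} now implies $H_{j+1}+\frac{17}{16}\,(O_{j+1}-O_j)\le(1+2\theta)\,(H_j+\zeta)$. Iterating, with $O_0=0$ and $2\theta J\le0.02$,
\begin{equation}\label{eq:telescoped}
H_J+\frac{17}{16}\,O_J\le e^{0.02}\,(H_0+J\zeta)\,.
\end{equation}

It remains to analyze the last draw. Write $t=t_J\ge4\beta e^{L/2}$, $\nu=\nu_{t,b_J}$, and $\mu=\mu_{t,\,b_J-\nabla f(x)}$. Both measures are $t$-strongly log-concave, and $\nabla\log(\mu/\nu)=\nabla f-\nabla f(x)$. By~\eqref{eq:lsi},
\[
W_2^2(\mu,\nu)\le\frac{\beta^2}{t^2}\,\E_\nu\norm{\cdot-x}^2\,,\qquad
\KL(\mu\|\nu)\le\frac{\beta^2}{2t}\,\E_\mu\norm{\cdot-x}^2\le\frac{2\beta^2}t\,\E_\nu\norm{\cdot-x}^2\,.
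\]
Talagrand's inequality and the bound $d/t$ on the total variance of $\nu$ give $\E\,\E_\nu\norm{\cdot-x}^2\le4\,(H_J+d)/t$. By the chain rule and convexity,
\[
\KL(q'\|\tilde\pi)\le O_J+\E\,\KL(\mu\|\nu)\le O_J+\frac{e^{-L}}2\,(H_J+d)\le\frac{16}{17}\,\Bigl(H_J+\frac{17}{16}\,O_J\Bigr)+\zeta\,.
\]
Since $\frac{16}{17}\,e^{0.02}<0.97$, the claim follows from~\eqref{eq:telescoped}.
\end{proof}

\subsection{Correcting the split distribution}

\begin{lemma}\label{lem:reject}
Suppose that $x\sim\tilde\pi$ exactly in a trial of Algorithm~\ref{alg:main}. Then the trial accepts with probability at least $1/15$. Given acceptance, the law of $z$ is within $2e^{-L}$ of $\pi$ in total variation.
\end{lemma}

\begin{proof}
The pair $(x,z)$ has law $\tilde P\propto\exp(-f(x)-g(z)-\norm{x-z}^2/(2h))$. Let $P$ be the law of $(x,z)$ when $z\sim\pi$ and $x=z-h\nabla f(z)+\sqrt h\,G$, with $G\sim\gamma$ independent. Expanding the square shows that $P\propto e^\Theta\tilde P$. An accepted pair therefore has law $P$ conditioned on $\{|\Theta|\le1\}$.

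We will use
\[
|\Theta|\le\frac\beta2\,\norm{x-z}^2+\frac h2\,\norm{\nabla f(z)}^2\,,\qquad\norm{\nabla f}^2\le2\beta\,(f-f(0))\,.
\]
Under $P$, Lemma~\ref{lem:gap} shows that $f(z)-f(0)\le2\bar d$ and $\norm G^2\le4\bar d$, except with probability $2e^{-L}$. Under $\tilde P$, the same lemma in dimension $2d$ shows that $f(x)-f(0)+\norm{x-z}^2/(2h)\le4\bar d$ with probability at least $1/2$. Both steps use that $0$ minimizes $f$ and $g$.

On either event, $|\Theta|\lesssim\beta h\bar d=c_0$, so $|\Theta|\le1$. Thus $P(|\Theta|>1)\le2e^{-L}$, and the acceptance probability is at least $e^{-2}/2>1/15$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:ext}}\label{ssec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Accuracy.} In the draw~\eqref{eq:draw} for $\mu_{2\beta,0}$, the law of $z$ is $\beta$-strongly log-concave with mode $0$. Lemma~\ref{lem:gap} gives $\E\norm z^2\lesssim d/\beta$, and hence $\E\norm x^2\lesssim d/\beta$. By~\eqref{eq:lsi},
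\[
\KL(\mu_{2\beta,0}\|\tilde\pi)\le\frac1{2\alpha}\,\E\norm{\nabla f(x)-2\beta x}^2\lesssim\kappa d\,.
\]
By Lemma~\ref{lem:cycle}, after $\lceil40L\rceil$ cycles the relative entropy is $\cO(\kappa de^{-L}+L\zeta)$. This is at most $e^{-L/2}$ when $C_0$ is large. By Pinsker's inequality, replacing $x$ by an exact sample from $\tilde\pi$ in every trial changes the output law by at most $\lceil15L\rceil\,e^{-L/4}$. By Lemma~\ref{lem:reject}, the modified algorithm has error at most $3e^{-L}$. The total is at most $\eps/2$.

\emph{Cost.} A run uses $\cO(N)$ calls of each kind at the starts of arcs, and $N\lesssim1+n\sqrt{\alpha/\alpha_t}$. In addition, it uses one gradient per kick and one RGO call per redraw. Since $\chi\le(\kappa/n)\sqrt{\alpha/\alpha_t}$, the mean number of kicks is at most
\[
\lambda NT\lesssim L^2\sqrt{\bar d}\,(\chi+\chi^2)\le L^2\sqrt{\bar d}\,\Bigl(\frac\kappa n+\frac{\kappa^2}{n^2}\Bigr)\sqrt{\frac\alpha{\alpha_t}}\le2n\sqrt{\frac\alpha{\alpha_t}}\,.
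\]
The last step is the definition of $n$. The mean number of redraws is at most $\omega NT\lesssim L\kappa\bar d\,\alpha/\alpha_t$.

Sum over $\alpha_{t_j}=2^j\alpha$, and use $J\le L\le n\le L\kappa\bar d$. One cycle then costs $\cO(n)$ gradients and $\cO(L\kappa\bar d)$ RGO calls in expectation. There are $\cO(L^2)$ cycles, and $\bar d\le2dL$, which gives the stated bounds in expectation.

The total numbers of kicks and redraws are dominated by Poisson variables whose means are the bounds just obtained, and these are at least $L$. Stopping when either exceeds $e^2$ times its bound adds at most $2e^{-L}\le\eps/2$ to the error.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
Run the proximal sampler~\cite{LST21} with step size $1/(2\beta)$. By~\cite{CCSW22}, $k$ exact iterations multiply the KL divergence by at most $(1+\alpha/(2\beta))^{-2k}$ under a log-Sobolev inequality. The same holds for the $\chi^2$ divergence under a Poincar\'e inequality. If $\pi$ is log-concave, the KL divergence after $k$ iterations is at most $2\beta W_2^2(\rho_0,\pi)/k$. In each case, $k=\cO(K)$ iterations give error $\eps/2$.

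Each iteration samples from a density proportional to $\exp(-f-\beta\norm{\cdot-y}^2-g)$. Its smooth part is $\beta$-convex and $3\beta$-smooth, and its mode is given by one proximal call. Apply Theorem~\ref{thm:main} to it with accuracy $\eps/(2k)$, and sum the errors.
\end{proof}

\subsection{Reduction to a shared minimizer}\label{ssec:reduction}

We recall the reduction of~\cite{LST21} and~\cite[\S5.8]{LC26}. Translate so that $x_*=0$, and put
\[
\ell(x)\deq\ip{\nabla f(0)}x-\frac{\alpha_g}2\,\norm x^2\,.
\]
The function $f-\ell$ is $\alpha$-convex and $\tilde\beta$-smooth, where $\tilde\beta\deq\beta+\alpha_g\le2\beta$, and $g+\ell$ is convex. Both are minimized at $0$, because $-\nabla f(0)\in\partial g(0)$.

Completing the square shows that an RGO call for $g+\ell$ with step size below $1/\alpha_g$ is one RGO call for $g$. All our step sizes are at most $1/\tilde\beta$, and $\tilde\beta\ge2\alpha_g$. So the reduction applies, and it changes $\kappa$ by at most a factor of $2$.

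\section{Proof of the corrected kick theorem}\label{sec:kickproof}

\begin{proof}[Proof of Theorem~\ref{thm:kick}]
Let $k\deq\norm\delta$. If $k=0$ or $k>k_0$, take $\xi_\delta=0$, $\psi_\delta(v)=\ip\delta v-k^2/2$, and $\tau_\delta=k^2/2$. Then $e^{\psi_\delta}\gamma=\cN(\delta,I_d)$, and both sides of~\eqref{eq:kick} equal $\gamma$.

Suppose now that $0<k\le k_0$. The map will change only the coordinate $s=\ip\delta v/k$, so we work on the line. Let $\varphi$ be the standard Gaussian density. Let $[s]$ be the projection of $s$ onto $I\deq[-\sqrt{2L},\sqrt{2L}]$, and set
\[
\psi(s)\deq k\,(s-[s])\,,\qquad\tau\deq\int(e^\psi-1)\,\varphi\,.
\]
The function $\psi$ is odd and vanishes on $I$. Also, $\varphi(\sqrt{2L}+a)\le e^{-L}\varphi(a)$ for $a\ge0$. Therefore
\begin{equation}\label{eq:tails}
0\le\tau=\int(e^\psi-1-\psi)\,\varphi\lesssim k^2e^{-L}\,,\qquad\int|e^\psi-1|\,\varphi\lesssim e^{-L}\,.
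\end{equation}

\emph{The map.} The shift $s\mapsto s-k$ sends $e^\psi\varphi$ to $\ell_0\varphi$, while~\eqref{eq:kick} asks for $\ell_1\varphi$, where
\[
\ell_0(s)\deq\exp\bigl(k^2/2-k\,[s+k]\bigr)\,,\qquad\ell_1(s)\deq1+\tau-k\,[s]\,.
\]
Both measures have mass $1+\tau$. As $k\sqrt L$ is small, we have $\ell_1\ge1/2$, and $|\ell_0-\ell_1|\le\epsilon_0$ for some $\epsilon_0\lesssim k^2L$ with $\epsilon_0\le1/18$. Define
\[
\Phi_i(s)\deq\int_{-\infty}^s\ell_i\varphi\,,\qquad S(s)\deq\Phi_1^{-1}\bigl(\Phi_0(s-k)\bigr)\,,\qquad\xi(s)\deq\frac{s-k-S(s)}k\,.
\]
Then $S$ sends $e^\psi\varphi$ to $\ell_1\varphi$, which is~\eqref{eq:kick}. The functions $\Phi_0$ and $\Phi_1$ are explicit in terms of the Gaussian distribution function on each of three intervals, and inverting $\Phi_1$ is a monotone scalar equation.

\emph{The size of the correction.} Since the masses agree, the Gaussian tail bound gives
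\[
|\Phi_0(s)-\Phi_1(s)|\le\epsilon_0\int_{|s|}^\infty\varphi\le\frac{2\epsilon_0\,\varphi(s)}{1+|s|}\,.
\]
Within distance $1/(1+|s|)$ of $s$, we have $\Phi_1'\ge\frac12e^{-3/2}\varphi(s)\ge\varphi(s)/9$. Hence $|\Phi_1^{-1}(\Phi_0(s))-s|\le18\epsilon_0$ for all $s$, and $|\xi|\lesssim kL$.

\emph{The mean of the correction.} Let $p\deq\int_I\varphi$. Gaussian integration by parts gives
\[
\int Se^\psi\varphi=\int s\,\ell_1\varphi=-kp\,,\qquad
\int s\,e^\psi\varphi=k\int_{\R\setminus I}e^\psi\varphi=k\,(1+\tau-p)\,.
\]
It follows that
\[
k\int\xi e^\psi\varphi=k\,(1+\tau-p)-k\,(1+\tau)+kp=0\,.
\]
By~\eqref{eq:tails}, $|\int\xi\varphi|=|\int\xi\,(1-e^\psi)\,\varphi|\lesssim e^{-L}\sup|\xi|$.
\end{proof}

\section{Conclusion}

We have shown that $\tO(\kappa^{1/2}d^{1/4}+\kappa^{2/3}d^{1/6})$ gradients suffice for composite log-concave sampling from a cold start, with no regularity assumption on $g$. For $\kappa\le\sqrt d$, this equals the warm-start rate of~\cite{CCLZ26a,YGC26} for smooth targets.

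\paragraph{Limitations}
The statement one would most like is that $\sqrt\kappa\,d^{o(1)}$ gradients suffice for every convex $g$ and every $\kappa$, with no more RGO calls than in~\cite{LC26}. We neither prove nor disprove it, and our result falls short in three ways.

First, the term $\kappa^{2/3}d^{1/6}$ dominates when $\kappa>\sqrt d$. It comes from the factor $\chi$ in~\eqref{eq:friction}: the correction to the kick acts as friction, which we bound by the global smoothness of $f$. Second, there is a polynomial gap between $d^{1/4}$ and the known lower bounds on the gradient count. Third, our final rejection step uses $h\asymp1/(\beta\bar d)$, which leads to $\tO(\kappa d)$ RGO calls. If the two oracles are charged equally, the bound of~\cite{LC26} remains the better one.

\end{document}
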